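\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{Th}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{expl}[thm]{Example}

\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\FF}{\mathcal F}
\newcommand{\EE}{\mathcal E}
\newcommand{\CC}{\mathcal C}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\DD}{\mathbf D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \emph{#2}}

\begin{document}

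\title[Irreducible $p$-local compact groups at odd primes]{Irreducible $p$-local compact groups at odd primes. The classification in all ranks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime. We classify the irreducible $p$-local compact groups of every rank. Each is a central product of a torus, of $p$-compact groups from a short list, and of factors whose maximal torus has index $p$. It follows that there are finitely many of each rank, as Gonz\'alez conjectured, and that an infinite simple fusion system either comes from a $p$-compact group or is one of those classified by Oliver and Ruiz.
\end{abstract}

\maketitle
\tableofcontents

The $p$-local compact groups of Broto, Levi and Oliver \cite{BLO3} are algebraic models for compact Lie groups and $p$-compact groups at a prime $p$. Such an object is a triple $(S,\FF,\LL)$, where $\FF$ is a saturated fusion system over a discrete $p$-toral group $S$ and $\LL$ is a centric linking system. Since $\LL$ exists and is determined by $\FF$ \cite{LL}, we speak mostly of $\FF$. We write $T$ for the maximal torus of $S$, and call $W=\Aut_\FF(T)$ the \emph{Weyl group}.

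As a substitute for connectedness, Gonz\'alez \cite{G} calls $\FF$ \emph{irreducible} if it has no proper normal subsystem over a subgroup containing $T$. His main theorem lists the irreducible systems of rank $1$; for odd $p$ the circle is the only one. He also describes an example of rank $2$ at $p=3$ that comes from no Lie group or $p$-compact group. Gonz\'alez, Lozano and Ruiz \cite{GLR} found such examples for every odd $p$. Oliver and Ruiz \cite{OR} found many more when they classified the simple fusion systems over infinite nonabelian groups $S$ with an abelian subgroup of index $p$. The connected $p$-compact groups, for their part, are classified at odd primes by reflection groups over $\Z_p$ \cite{AGMV}. We show that these two sources account for everything.

\begin{Th}\label{thmA}
Let $p$ be odd. A $p$-local compact group is irreducible if and only if its fusion system is isomorphic to $(\FF_0\times\FF_1\times\dots\times\FF_k)/Z$, where $\FF_0$ is the fusion system of a discrete $p$-torus, $Z$ is a finite central subgroup, and each of $\FF_1,\dots,\FF_k$ is one of the following.
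\begin{enumerate}[(i)]
\item The fusion system of a connected $p$-compact group whose Weyl group is the irreducible reflection group $\Sigma_n$ or $G(m,m,n)$, where $n\ge2p$ and $1<m\mid p-1$.
\item The fusion system of a connected $p$-compact group whose Weyl group is irreducible of type $F_4$, $E_6$, $E_7$ or $E_8$ if $p=3$, or of type $E_8$ if $p=5$.
\item An irreducible fusion system whose maximal torus has index $p$ and whose Weyl group acts rationally irreducibly.
\end{enumerate}
A system as in (iii) has finite center, and its quotient by the center is one of the simple systems classified in \cite{OR}.
\end{Th}

The classification also has a uniform description. A subgroup $X\le\Aut(T)$ of order $p$ is a \emph{$p$-cycle} if $T_X=[T,X]$ has rank $p-1$. We then write $T^X$ for the maximal torus of $C_T(X)$, and $Z_1(X)$ for the group $C_{T_X}(X)$, which has order $p$. A \emph{root datum} is a triple $\DD=(T,W,\RR)$, where $T$ is a discrete $p$-torus and $W\le\Aut(T)$ is a finite group generated by a conjugation invariant set $\RR$ of subgroups $R\cong AGL_1(p)$, the \emph{root groups}, such that:
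\begin{itemize}
\item[(R1)] $X=O_p(R)$ is a $p$-cycle, and $R$ centralizes $T^X$;
\item[(R2)] either $R$ centralizes $Z_1(X)$ (\emph{type $SU$}), or it acts on $Z_1(X)$ and on $X$ by mutually inverse characters (\emph{type $PU$});
\item[(R3)] distinct root groups have distinct subgroups $O_p(R)$.
\end{itemize}
The two types are modeled on $AGL_1(p)\le\Sigma_p$ acting on the tori of $SU(p)$ and $PU(p)$. In Section \ref{Roots} we attach a root datum $\DD(\FF)$ to every saturated fusion system.

\begin{Th}\label{thmB}
Let $p$ be odd. The assignment $\FF\mapsto\DD(\FF)$ is a bijection between isomorphism classes of irreducible $p$-local compact groups and isomorphism classes of root data.
\end{Th}

At odd primes this settles \cite[Conjecture 6.2]{G}, and the question that follows it on the faithfulness of the action of $S/T$.

\begin{Th}\label{thmC}
Let $p$ be odd.
\begin{enumerate}[(i)]
\item If $\FF$ is irreducible, then $C_S(T)=T$ and every element of $S$ is $\FF$-conjugate into $T$.
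\item There are finitely many irreducible $p$-local compact groups of each rank.
\item If $S$ is infinite and $\FF$ has no proper nontrivial normal subsystem, then either $|S/T|=p$, or $\FF$ is as in Theorem \ref{thmA}(i) or (ii).
\end{enumerate}
\end{Th}

The prime $2$ is not treated here. Theorem \ref{thmA} aside from its last sentence, and Theorem \ref{thmB}, do not use \cite{OR}. The classification of finite simple groups enters our proofs only for $p\ge5$, through two results on complex linear groups quoted in the appendix.

The paper is organized as follows. Section \ref{Background} collects background. Section \ref{Essential} describes the essential subgroups that do not contain $T$. It extends the analysis of \cite[\S2]{OR}, using the classical device of comparing an abelian normal subgroup with a conjugate. Section \ref{Roots} constructs $\DD(\FF)$, and Section \ref{Generation} gives generators for an arbitrary $\FF$. Section \ref{Models} realizes all root data, and Section \ref{Proofs} proves the three theorems. The appendix classifies the Weyl groups that occur when $p^2$ divides their order. Its argument is modeled on Jordan's theorem on primitive groups containing a $p$-cycle, and it uses the Green correspondence in the manner of \cite{COS}.

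\section{Background on $p$-local compact groups and toral elements}\label{Background}

Throughout, $p$ is odd, $\FF$ is a saturated fusion system over $S$, and $C=C_S(T)$. The maximal torus of $P\le S$ is written $P_0$. As in \cite[Definition 1.9]{G}, a saturated subsystem $\EE$ over a strongly closed subgroup $S_1$ is \emph{normal} if:
\begin{itemize}
\item[(N2)] $\gamma f\gamma^{-1}$ lies in $\EE$ for all $P\le Q\le S_1$, $f\in\Hom_\EE(P,Q)$ and $\gamma\in\Hom_\FF(Q,S)$;
\item[(N4)] each $f\in\Aut_\EE(S_1)$ extends to $\tilde f\in\Aut_\FF(S_1C_S(S_1))$ with $[\tilde f,C_S(S_1)]\le Z(S_1)$.
\end{itemize}
A subgroup $P$ is \emph{essential} if it is centric and fully normalized and $\Out_\FF(P)$ has a strongly $p$-embedded subgroup. We use the following facts freely.
\begin{itemize}
\item $\Out_\FF(P)$ is finite, and $P<N_Q(P)$ whenever $P<Q$. Some morphism defined on $N_S(P)$ sends $P$ to any given fully normalized conjugate. Morphisms between subgroups of $T$ are restrictions of elements of $W$. See \cite[\S\S1--2]{BLO3} and \cite[Lemma 1.7]{BLO6}.
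\item (Alperin's theorem.) Every morphism is a composite of restrictions of automorphisms of $S$ and of essential subgroups, and the latter form finitely many $S$-classes \cite[Proposition 1.3]{OR}, \cite[Corollary 3.5]{BLO3}.
\item Centralizers of fully centralized subgroups, direct products, and quotients by normal subgroups are saturated \cite[Theorem 2.3]{BLO6}, \cite[Propositions 1.13 and A.3]{G}.
\item The subgroup $C$ is centric and weakly closed. So $N=\Aut_\LL(C)$ contains $S$ as a Sylow $p$-subgroup and $C$ as a normal subgroup of finite index, and $C_N(C)\le C$. The morphisms between overgroups of $C$ are the conjugations by elements of $N$, and $N$ maps onto $W$.
\end{itemize}
We also use coprime action in these locally finite groups. In particular, a subgroup of $\Aut_\FF(P)$ that stabilizes a chain of subgroups of $P$ is a $p$-group.

An element or subgroup of $S$ is \emph{toral} if it is $\FF$-conjugate into $T$. Part (c) below extends an argument used for $p=2$ in \cite[\S2]{G}.

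\begin{lmm}\label{toral}
\begin{enumerate}[(a)]
\item Toral elements of $C$ lie in $T$. If $Q$ is a toral subgroup, some $\varphi\in\Hom_\FF(N_S(Q),S)$ sends $Q$ into $T$.
\item If $x$ is toral, so is every element of $xT$.
\item If $x$ is toral, then $[x,C]\le T$, and the toral elements of $xC$ are those of $xT$.
\item If $Q\ge T$ is generated by toral elements, every $\varphi\in\Hom_\FF(Q,S)$ is conjugation by an element of $N$.
\end{enumerate}
\end{lmm}

\begin{proof}
(a) The first claim is \cite[Lemma 1.14]{G}. A fully normalized conjugate of $Q$ is fully centralized, so it centralizes $T$, and hence lies in $T$.

(b) Put $T^x=C_T(x)_0$. The group $\gen xT^x$ is toral, by the extension axiom. Since $T=[T,x]T^x$, every element of $xT$ is $T$-conjugate into $xT^x$.

(c) Let $\Omega$ be the set of toral cosets of $T$ in $xC$. Suppose that $xT$ and $xcT\in\Omega$ commute. After changing $c$ by an element of $T$, it normalizes $xT^x$, hence also $Q=\gen xT^x$. With $\varphi$ as in (a), $\varphi(c)\in T\varphi(xc)$ is toral, so $c\in T$. Thus distinct members of $\Omega$ never commute. The finite $p$-group $C\gen x/T$ acts on $\Omega$ by conjugation, and $xT$ has exactly one fixed point. So $|\Omega|\equiv1\pmod p$, and the whole group has a fixed point. This point commutes with all of $\Omega$, so $\Omega=\{xT\}$.

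(d) We may assume that $Q'=\varphi(Q)$ is fully normalized. The elements of $\Aut_\FF(Q')$ stabilizing $1\le T\le Q'$ form a normal $p$-subgroup, so they lie in $\Aut_S(Q')$. By (c), $\varphi\Aut_C(Q)\varphi^{-1}$ consists of such elements. Hence $\varphi$ extends to $QC$.
\end{proof}

Let $X$ be a $p$-cycle and $\zeta$ a primitive $p$-th root of unity. As $X$-modules, $T_X$ and $T/T^X$ are isomorphic to $\Q_p(\zeta)/\Z_p[\zeta]$. So the proper invariant subgroups of $T_X$ form a chain of subgroups $Z_j=Z_j(X)$ of order $p^j$. An automorphism of $T_X$ of finite order that commutes with $X$ is an element of $X$ times a scalar of order dividing $p-1$. Also $T=T_XT^X$ and $C_T(X)=Z_1T^X$.

A finite $p$-subgroup of $GL_n(\Q_p)$ has order at most $p$ if $n<2p-2$, and at most $p^2$ if $n=2p-2$. Hence two distinct $p$-cycles $X,X'$ in a finite $p$-group commute, and $T_X\cap T_{X'}$ is finite. They are therefore \emph{orthogonal}, meaning that $T_X\le T^{X'}$ and $T_{X'}\le T^X$.

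\section{Essential subgroups that do not contain the maximal torus}\label{Essential}

\begin{prop}\label{ess}
Let $P$ be essential with $T\not\le P$. Put $G=\Aut_\FF(P)$ and $A=P\cap T$. Let $\Aut_S(P)\le M<G$ be such that $M/\Inn(P)$ is strongly $p$-embedded in $\Out_\FF(P)$. Then there are a $G$-conjugate $B$ of $A$, an element $t$ with $N_T(P)=A\gen t$, and a $p$-element $u'\in G\setminus M$ with the following properties, where
\[
E=AB,\qquad Y=A\cap B,\qquad u=c_t,\qquad \Lambda=\gen{u,u'}.
\]
\begin{enumerate}[(a)]
\item $P_0[E,E]\le Y\le Z(E)$, and $\Lambda$ normalizes $E$ and centralizes $Y$ and $P/E$.
\item A $p$-element of $G$ that normalizes $E$ and centralizes $Y$ and $E/Y$ is inner. Moreover $C_S(\varphi E)\le\varphi P$ for every $\varphi\in\Hom_\FF(P,S)$.
\item $E/Y=\bigoplus_{i=1}^nE_i/Y$, where $E_i=Y\gen{x_i,y_i}$ with $x_i\in B$ and $y_i\in A$, and $E_i/Y\cong\F_p^2$. The group $P$ permutes the pairs $(x_iY,y_iY)$ transitively, and $\Lambda$ acts on $E/Y$ as $SL_2(p)$, diagonally on the summands.
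\item The $x_i$ induce pairwise orthogonal $p$-cycles $X_i$ on $T$. We have $t=t_1\cdots t_n$ with $t_i\in T_{X_i}$ and $y_i=[x_i,t_i]$. Also $T=P_0T_{X_1}\cdots T_{X_n}$, and $T/A$ is the direct product of the images of the $T_{X_i}$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $g\in G\setminus M$ with $|A:A\cap g(A)|$ as small as possible, and put $B=g(A)$. Then $P_0\le Y$, so $\bar A=A/Y$ and $\bar B=B/Y$ are finite of the same order. Let $J=C_{T/A}(B)$. For $sA\in J$, the rule $bY\mapsto[b,s]Y$ is a homomorphism $\theta_s\colon\bar B\to\bar A$. This defines a $P$-equivariant homomorphism $\theta\colon J\to\Hom(\bar B,\bar A)$. Note that $C_J(P)=N_T(P)/A\ne1$.

\step1{$\theta_s$ is an isomorphism for every $s\in N_T(P)\setminus A$.}

Since $P$ is centric, $c_s$ is a non-inner $p$-element of $M$, so $g^{-1}c_sg\notin M$. Let $Y_1/Y$ be the kernel of $\theta_s$. Then $Y_1\le B\cap c_s(B)$, so $g^{-1}(Y_1)\le A\cap g^{-1}c_sg(A)$. The choice of $g$ gives $Y_1=Y$.

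Also $A\ne B$. Otherwise $c_s$ and $gc_sg^{-1}$ would stabilize $1\le A\le P$ and generate a $p$-group, against strong $p$-embedding. Taking $s$ of order $p$ modulo $A$, we see that $\bar A\cong\bar B\cong\F_p^n$ with $n\ge1$. The kernel of $\theta$ is $P$-invariant and has no nontrivial fixed point, so $\theta$ is injective. We regard $J$ as a space of $n\times n$ matrices.

\step2{The structure of $J$.}

Suppose that $\dim J>n$. By the Chevalley--Warning theorem, the number of singular matrices in $J$ is divisible by $p$. They are permuted by $P$, which fixes $0$, so $P$ fixes a nonzero one. This contradicts Step 1. Hence $\dim J\le n$. In particular $C_T(B)_0=P_0$.

The group $\bar B$ acts faithfully on $T$ by Lemma \ref{toral}(a). Decompose this action rationally. We obtain $T=P_0\prod_KT_K$, where $K$ runs through a set of hyperplanes of $\bar B$ with trivial intersection, and $T_K$ is a subtorus of rank $m_K(p-1)>0$ on which $\bar B/K$ acts with finitely many fixed points. The fixed points of $B$ on $T_KA/A$ form a subspace $J_K\le J\cap\Hom(\bar B/K,\bar A)$ of dimension $m_K$.

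Choose $K_1,\dots,K_n$ among these hyperplanes with trivial intersection. The $J_{K_i}$ are independent, so each has dimension one and $J=\bigoplus J_{K_i}$. As $J$ contains an invertible matrix, it is the space of diagonal matrices in suitable bases of $\bar B$ and $\bar A$. Its elements of rank one lie in the $J_{K_i}$, so no other $K$ occurs. The group $P$ permutes the $J_{K_i}$, and it does so transitively by Step 1.

Choose $x_i\in B$ spanning the line $\bigcap_{j\ne i}K_j$, and $t_i\in T_{K_i}$ spanning $J_{K_i}$, so that $P$ permutes the cosets $x_iY$ and $t_iA$. This is possible because a $p$-group acts trivially on a line. Put $t=\prod t_i$ and $y_i=[x_i,t_i]$. Then $T_{X_i}=T_{K_i}$ and $N_T(P)=A\gen t$. The kernel of $\prod(T_{K_i}A/A)\to T/A$ has no nontrivial $B$-fixed point, so it is trivial. This proves (d).

\step3{The group $\Lambda$.}

Let $u'=gug^{-1}$. Since $u$ centralizes $A$ and $P/A$, and $u'$ centralizes $B$ and $P/B$, (a) holds. We claim that
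\begin{equation}\label{star}
\text{every $p$-subgroup $H\le G$ normalized by $\Lambda$ lies in $\Inn(P)$.}
\end{equation}
Indeed, the $p$-groups $H\gen u$ and $H\gen{u'}$ lie in $M$ and $gMg^{-1}$ respectively, by strong $p$-embedding.

If $\beta$ is as in (b), its $\Lambda$-conjugates centralize $Y$ and $E/Y$ and agree on $P/E$. So they generate a $p$-group, and $\beta$ is inner. If $C_S(\varphi E)\not\le\varphi P$, some element of $C_S(\varphi E)\setminus\varphi P$ normalizes $\varphi P$, and gives a non-inner $\beta$. This proves (b).

Identify $\bar B$ with $\bar A$ by means of $u-1$. On $E/Y=\bar A\oplus\bar B$ we then have
\[
u=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad u'=\begin{pmatrix}1&0\\ \eta&1\end{pmatrix}.
\]
Here $\eta$ commutes with $P$, and it is invertible by Step 1 applied to $g^{-1}$. A transitive permutation module for a $p$-group has a one-dimensional socle, so $\eta$ is a nonzero scalar plus a nilpotent. Replacing $u'$ by a power, we may assume that $\epsilon=\eta+2$ is nilpotent.

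The elements of $\Lambda$ whose matrix is congruent to $1$ modulo $\epsilon$ form a normal $p$-subgroup. By \eqref{star} they are inner, so they preserve $\bar B$. The matrix $m=uu'$ satisfies $m^2=\epsilon m-1$, whence $m^4=(\epsilon^3-2\epsilon)m+1-\epsilon^2$. Thus $m^4$ is one of these elements, and its upper right entry $\epsilon^3-2\epsilon$ vanishes. So $\epsilon=0$, and (c) follows.
\end{proof}

\section{The root datum of a $p$-local compact group}\label{Roots}

Let $x\in S$ be a toral element that induces a $p$-cycle $X$. Put $S^X=C_S(T^X)=C\gen x$. The subgroup $T^X$ is fully centralized, so $\CC=C_\FF(T^X)$ is a saturated fusion system over $S^X$. Since $W$ controls fusion in $T$, a subgroup of $S^X$ containing $T^X$ is toral in $\CC$ if and only if it is toral in $\FF$. By Lemma \ref{toral}, the toral elements of $S^X$ form the group $T\gen x$.

We say that $X$ has \emph{type $SU$} if $\gen xZ_1$ is toral, equivalently if $\gen xC_T(x)$ is toral, and \emph{type $PU$} otherwise. This does not depend on the choice of $x$. Put $j=2$ in the first case and $j=1$ in the second.

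\begin{prop}\label{rankone}
After changing $x$ within $xT$, there is $\sigma\in N$ of order $p-1$ such that the following holds for $S_X=T_X\gen x$, $N_X=S_X\gen\sigma$ and $\Gamma=\gen xZ_j$.
\begin{enumerate}[(a)]
\item $\gen{x,\sigma}\cong AGL_1(p)$ maps isomorphically onto a subgroup $R_X\le W$ that satisfies (R1) and (R2), with the type of $X$.
\item $[C,N_X]\le T_X$.
\item $\gen x[\Gamma,\Gamma]$ is toral and $\Gamma$ is not.
\item Let $T^X\le Q\le T\gen x$ be non-toral, and suppose that $\Aut_\CC(Q)$ does not normalize $Q\cap T$. Then $Q$ is $T$-conjugate to $\Gamma T^X$, and every $p$-element of $\Aut_\CC(Q)$ acts trivially on $Q/(Q\cap S_X)$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $x$ is toral in $\CC$, there is a $\CC$-essential subgroup $P$ not containing $T$. Apply Proposition \ref{ess} to it. Then $n=1$, $T^X\le Y$ and $E=P\cap T\gen x$, and we may take $x=x_1$. By \ref{ess}(b), $E$ is not toral and $C_T(x)\le A$.

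If $E$ is abelian, then $A=C_T(x)$ and $Y=T^X$, and $X$ has type $PU$. Otherwise $Y=C_T(x)$ and $B=\gen xC_T(x)$, and $X$ has type $SU$. In both cases $A/Y=C_{T/Y}(x)$, so $Y$ and $A$ do not depend on $P$.

Let $P^\flat=\{s\in S^X\mid[E,s]\le Y\}$. This group contains $P$ and centralizes $Y$, so $P^\flat=P$ by \ref{ess}(b). Now $S^X$ normalizes $xT$ by Lemma \ref{toral}(c), and $T$ is transitive on the cosets of $T^X$ in $xT$. Hence $S^X=TN_{S^X}(xT^X)=TP$. In particular $N_{S^X}(P)=P\gen t$, and all $\CC$-essential subgroups not containing $T$ have the same order.

Choose $\sigma\in\Lambda$ of order $p-1$ inducing a generator of the diagonal subgroup of $SL_2(p)$. By \ref{ess}(b) it normalizes $\Aut_{S^X}(P)=\Inn(P)\gen u$, so it extends to $P\gen t$. That group is too large to be conjugate into an essential subgroup not containing $T$. By Alperin's theorem, $\sigma$ therefore extends to $PT=S^X$. So it is induced by a $p'$-element of $N$ that centralizes $T^X$, which we also call $\sigma$. The $p'$-element $\sigma^{p-1}$ centralizes $x$ and $A/T^X\ne1$. Hence it centralizes $T$, and so $PT\ge C$. Thus $\sigma^{p-1}=1$.

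Rechoose $x$ to generate $[B,\sigma]$, and let $y$ generate $[A,\sigma]\le T_X$. Both have order $p$. Then $\gen{x,y}\cap T$ is an $X$-invariant subgroup of $T_X$ of order $p^j$, so $\gen{x,y}=\Gamma$. Also $Y=T^X[\Gamma,\Gamma]$ and $E=\Gamma T^X$. This gives (a) and (c). The group $K=C_P(\sigma)$ normalizes, and so centralizes, $\gen x$. Since $S^X=PT=S_XK$, the group $S^X$ normalizes $N_X$. Hence $[C,N_X]\le C\cap N_X=T_X$, which is (b).

In (d), Alperin's theorem shows that $Q$ is $\CC$-conjugate into some such $P$, and hence into $E$. A subgroup of $E$ that does not cover $E/Y$ is $\Lambda$-conjugate into $A$. So the image of $Q$ covers $E/Y$, and it equals $E$ because it contains $T^X$. Every $\CC$-conjugate of $E$ lies in $T\gen x$ but not in $T$, and contains $T^X$ with the same index. It therefore meets $T$ in $A$, and is $T$-conjugate to $E$. So we may assume that $Q=E$, and $E$ is fully normalized in $\CC$.

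The stabilizer $O$ of the chain $1\le Y\le E$ in $\Aut_\CC(E)$ is a normal $p$-subgroup, so it lies in $\Aut_{S^X}(E)$. Hence it normalizes $\Gamma=E\cap S_X$, and centralizes $E/\Gamma$. Let $\tau=\sigma^{(p-1)/2}$, which inverts $E/Y$. If $v\in\Aut_\CC(E)$ is a $p$-element, then $v\tau v^{-1}\in O\tau$ on $E$. So $v(\Gamma)=[E,v\tau v^{-1}]\le\Gamma$, and $v$ centralizes $E/\Gamma$ because $E=\Gamma T^X$.
\end{proof}

The groups $R_X$ and $N_X$ do not depend on any choice. Indeed, $R_X$ consists of all $w\in N_W(X)$ that centralize $T^X$ and act on $Z_1$ as the type prescribes, since such a $w$ lies in $X$ if it centralizes $X$. Next let $\widetilde N=C_N(C/T)$, a normal subgroup of $N$ containing $N_X$. Its intersection with $C_N(T)$ is a normal $p$-subgroup of $N$, and so lies in $C$. By (b), and since $N_X$ is generated by conjugates of $\sigma$,
\begin{equation}\label{NX}
N_X\text{ is generated by the $p'$-elements in the preimage of $R_X$ in }\widetilde N.
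\end{equation}

\begin{defi}
A \emph{root} of $\FF$ is a $W$-conjugate of a $p$-cycle induced by a toral element.
\end{defi}

If $X$ is induced by a toral element $x$ and $wXw^{-1}\le\Aut_S(T)$, Sylow's theorem gives a lift $n\in N$ of $w$ with $nxn^{-1}\in S$. So the roots in $\Aut_S(T)$ are induced by toral elements, and conjugate ones have the same type. We may thus define the type, $R_X$ and $N_X$ for all roots by conjugation. Putting $W_0=\gen{R_X\mid X\text{ a root}}$, we obtain the root datum
\[
\DD(\FF)=(T,W_0,\{R_X\}).
\]

\begin{lmm}\label{commute}
If $X$ and $X'$ are orthogonal roots, then $[N_X,N_{X'}]=1$.
\end{lmm}

\begin{proof}
The groups $R_X$ and $R_{X'}$ commute and meet trivially. By \eqref{NX}, $N_X$ and $N_{X'}$ normalize each other. Their commutator lies in $N_X\cap N_{X'}=T_X\cap T_{X'}$, which both centralize. So commutation with an element of $N_{X'}$ is a homomorphism from $N_X$ to a $p$-group, and is trivial by \eqref{NX}.
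\end{proof}

For a root $X\le\Aut_S(T)$, the $T_X$-conjugates of $\Gamma$ are the \emph{cells} with root $X$. They are the groups $\gen{x'}Z_j$ with $x'\in S_X\setminus T$, and two distinct ones never commute. Write $\Gamma'=[\Gamma,\Gamma]$. Since $N_{N_X}(\Gamma)=\Gamma Z_{j+1}\gen\sigma$, the group $N_{N_X}(\Gamma)/\Gamma$ acts faithfully on $\Gamma/\Gamma'\cong\F_p^2$ as a Borel subgroup of $SL_2(p)$. In particular it has a unique involution. Note also that $N_X$ centralizes $T^X\Gamma'$.

\section{Generators for the fusion system}\label{Generation}

Let $\Gamma=\Gamma_1\cdots\Gamma_n$ be a product of cells with distinct roots $X_i$. Choose involutions $\tau_i\in N_{N_{X_i}}(\Gamma_i)$, and put $\tau=\tau_1\cdots\tau_n$. By Lemma \ref{commute} the factors commute, and $\Gamma/\Gamma'=\prod\Gamma_i/\Gamma_i'$.

We say that $\Gamma\le P\le S$ is \emph{adapted} to $\Gamma$ if $P$ permutes the $\Gamma_i$ and $N_P(\Gamma_i)$ centralizes $\Gamma_i/\Gamma_i'$ for each $i$. Then $P$ permutes the cosets $\tau_i\Gamma_i$. Hence $[P,\tau]\le\Gamma$ and $P=\Gamma C_P(\tau)$.

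\begin{defi}
A \emph{root automorphism} of such a group $P$ is an automorphism of order prime to $p$ that commutes with $c_\tau$, centralizes $C_P(\tau)$, and normalizes each $\Gamma_i$, with determinant $1$ on $\Gamma_i/\Gamma_i'$.
\end{defi}

Since $\Gamma$ is generated by elements inverted by $\tau$, a root automorphism is determined by $\tau$ and its action on $\Gamma/\Gamma'$. Let $N_\FF(T)$ be the subsystem of those morphisms $P\to S$ that extend to $PT$.

\begin{thm}\label{gen}
Every root automorphism belongs to $\FF$, and $\FF$ is generated by $N_\FF(T)$ and the root automorphisms. Moreover, a root automorphism of $P$ lies in the group generated by $c_\tau$ and the maps $\psi^{-1}c_s\psi$, for $\psi\in\Hom_\FF(P,S)$ and $s\in N_T(\psi P)$.
\end{thm}

\begin{proof}
Let $\FF^*$ be generated by $N_\FF(T)$ and those root automorphisms that lie in $\FF$.

\step1{$\FF^*=\FF$.}

Otherwise, choose an essential subgroup $P$ of maximal order with $M=\Aut_{\FF^*}(P)\ne\Aut_\FF(P)$. Then $T\not\le P$. By the extension axiom and Alperin's theorem, $M$ contains the normalizer of $\Aut_Q(P)$ whenever $P<Q\le N_S(P)$. So $M/\Inn(P)$ is strongly $p$-embedded, and Proposition \ref{ess} applies. The $X_i$ are roots. Write $T_i=T_{X_i}$, $T^i=T^{X_i}$ and $Q_i=E_iT^i$. By \ref{ess}(b), applied to a fully normalized conjugate of $E$,
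\begin{equation}\label{rank}
\rk C_S(\varphi E)\le\rk P_0\qquad\text{for all }\varphi\in\Hom_\FF(E,S).
\end{equation}

We first show that no $E_i$ is toral. Suppose that $E_1$ is. Then all the $E_i$ are abelian, so $A$ centralizes $B$ and $A\cap T_i=\gen{y_i}$. By \ref{ess}(d), $T^1\cap A=P_0\gen{y_2,\dots,y_n}$ does not contain $y_1$. Thus $|Q_1/T^1|\ge p^2$. The group $Q_1$ is toral and normalized by $E$, so some $\varphi\colon EQ_1\to S$ sends $Q_1$ into $T$. Now $\varphi E$ acts on the torus $T/\varphi T^1$ of rank $p-1$, and fixes at least $p^2$ points. So it acts trivially there, and $\rk C_T(\varphi E)=\rk P_0+p-1$. This contradicts \eqref{rank}.

Each conjugate of $E_i$ therefore acts nontrivially on $T$, by Lemma \ref{toral}(a), and its centralizer has rank at most $\rk T^i$. Passing to a fully centralized conjugate, we see that $u'|_{E_i}$ extends to some $h\in\Aut_\FF(Q_i)$ normalizing $T^i$. The automorphisms $v=c_{t_i}$ and $v'=hvh^{-1}$ of $Q_i$ lie in $C_\FF(T^i)$. They centralize $Y$ and generate $SL_2(p)$ on $E_i/Y$, so $v'$ does not normalize $Q_i\cap T$.

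By Proposition \ref{rankone}(d), $\Gamma_i=Q_i\cap S_{X_i}$ is a cell, $Q_i=\Gamma_iT^i$, and $\gen{v,v'}$ centralizes $Q_i/\Gamma_i$. On $Q_i/T^i\Gamma_i'$ the maps $v$ and $v'$ are transvections with different axes. It follows that
\[
[E_i,\gen{v,v'}]=\Gamma_i,\qquad Y\le T^i\Gamma_i',\qquad E_i=\Gamma_iY.
\]
So $P$ is adapted to $\Gamma=\prod\Gamma_i$, and $c_\tau$ centralizes $Y$ and $P/E$ and inverts $E/Y$.

By \ref{ess}(b), the group $\gen{\Lambda,c_\tau}$ acts on $E/Y$ as $SL_2(p)$ with kernel inside $\Inn(P)$. By coprime action, it contains a $p'$-element $\alpha$ that commutes with $c_\tau$ and interchanges $A/Y$ and $B/Y$. This element normalizes $\Gamma_i=[E_i,\tau]$ and stabilizes the chain $1\le Y\le C_P(\tau)$. So it is a root automorphism, and $\alpha\in M$. But then $u'\in\gen{u,\alpha}\Inn(P)\le M$, a contradiction.

\step2{Morphisms in $\FF$ send cells to cells.}

For $N_\FF(T)$ this follows from Lemma \ref{toral}(d) and \eqref{NX}. Let $\alpha$ be a root automorphism of $P$, and $\Delta\le P$ a cell. If the root of $\Delta$ is $X_i$, then $\Delta\le S_{X_i}$ normalizes $\Gamma_i$ and centralizes $\Gamma_i/\Gamma_i'$, so $\Delta=\Gamma_i$. Otherwise $\Delta\le C_P(\tau)$ by Lemma \ref{commute}. In both cases $\alpha(\Delta)=\Delta$. Now use Step 1.

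\step3{Every root automorphism $\alpha$ of $P$ lies in $\FF$.}

Choose $x_i\in\Gamma_i\setminus T$ such that $P$ permutes the groups $\gen{x_i}\Gamma_i'$, and let $B$ be the product of these groups. If $n=1$, then $B$ is toral by Proposition \ref{rankone}(c). If $n>1$, we may assume the present step known for one cell. Apply it to $\Gamma$, which is adapted to each $\Gamma_i$. The resulting automorphisms move the $x_i$ into $T$ one at a time, so $B$ is toral again. Hence some $\psi\in\Hom_\FF(P,S)$ sends $B$ into $T$. By Step 2, $\psi P$ is adapted to the product of the cells $\psi\Gamma_i$, whose roots are distinct.

For each $P$-orbit $I$ of indices, choose $s_i\in Z_{j+1}(X_i)\setminus\Gamma_i$, for $i\in I$, so that $P$ permutes the cosets $s_i\Gamma_i$. Then $s_I=\prod s_i$ satisfies $[P,s_I]\le\Gamma$. Conjugation by $s_I$ is an automorphism $u_I$ of $P$. It induces a transvection with axis $\Gamma_i\cap T$ on $\Gamma_i/\Gamma_i'$ for $i\in I$, and centralizes the other cells. The same construction for $\psi P$, transported by $\psi$, gives $u_I'$ with axes $\gen{x_i}\Gamma_i'$.

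Let $H\le\Aut_\FF(P)$ be generated by $c_\tau$ and all the $u_I$ and $u_I'$. It centralizes $P/\Gamma$ and $\Gamma'$. On $\Gamma/\Gamma'$ it induces the full centralizer of $P$ in $\prod SL(\Gamma_i/\Gamma_i')$, and the kernel of this action is a $p$-group. So $C_H(c_\tau)$ contains a $p'$-element $\beta$ that agrees with $\alpha$ on $\Gamma/\Gamma'$. It normalizes $\Gamma_i=[\Gamma_i\Gamma',\tau]$ and stabilizes $1\le\Gamma'\le C_P(\tau)$. Thus $\beta$ is a root automorphism, and $\beta=\alpha$.
\end{proof}

\section{The realization of root data}\label{Models}

Let $\DD=(T,W,\RR)$ be a root datum, and put $V=\Q\otimes\Hom(\Z/p^\infty,T)$. Write $V=V_0\oplus V_1\oplus\dots\oplus V_k$, where $V_0=C_V(W)$ and the other summands are irreducible. A root group $R$ acts irreducibly on $[V,R]$, so it acts nontrivially on just one summand. Hence $W=W_1\times\dots\times W_k$, and we obtain root data $\DD_i=(T_i,W_i,\RR_i)$ on the subtori $T_i$ corresponding to the $V_i$. The kernel of $T_0\times\dots\times T_k\to T$ is finite and is centralized by $W$. By Theorem \ref{linear}, either $W_i$ has Sylow $p$-subgroups of order $p$, or it is one of the reflection groups in Theorem \ref{thmA}(i) and (ii).

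A \emph{model} for $\DD$ is a saturated fusion system $\FF$ with $\DD(\FF)=\DD$, $\Aut_\FF(T)=W$ and $C_S(T)=T$, in which every element is toral.

\begin{lmm}\label{quot}
A product of models is a model. If $\FF$ is a model for $(T,W,\RR)$, then its center is $C_T(W)$, and $\FF/Z$ is a model for $(T/Z,W,\RR)$ for each finite $Z\le C_T(W)$.
\end{lmm}

\begin{proof}
The first claim is clear, as is the inclusion of the center in $C_T(W)$. By Lemma \ref{toral}(d), $N_\FF(T)=\FF_S(N)$, and $N$ centralizes $C_T(W)$. A root automorphism of $P$ extends to one of $PC_T(W)$. So $C_T(W)$ is central by Theorem \ref{gen}.

For $\FF/Z$ only the root groups need checking. A subgroup is toral in $\FF$ if and only if its image is toral in $\FF/Z$. If $Z\cap T_X=1$, the type of $X$ is therefore unchanged. Otherwise $Z\cap T_X=Z_1(X)$ and $X$ has type $SU$. By Proposition \ref{rankone}(c) it has type $PU$ in $\FF/Z$. In both cases $R_X$ satisfies (R1) and (R2) on $T/Z$ with the new type, so it is still the root group.
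\end{proof}

\begin{prop}\label{exist}
Every root datum has a model. The systems in Theorem \ref{thmA}(i) and (ii) are models.
\end{prop}

\begin{proof}
By Lemma \ref{quot} we may assume that $W\ne1$ acts irreducibly on $V$.

\step1{The case where $W$ is as in Theorem \ref{thmA}(i) or (ii).}

There is a connected $p$-compact group with Weyl group $W$ acting on $T$ \cite[Theorem 1.1]{AGMV}. Its fusion system is saturated \cite[Theorem 10.7]{BLO3} and satisfies $C_S(T)=T$, and all its elements are toral \cite[Propositions 5.6 and 8.11]{DW}. So every $p$-cycle $X$ is a root. The pointwise stabilizer of $T^X$ in $W$ is a reflection subgroup $\Sigma_p$, which forces $R_X=N_{\Sigma_p}(X)$. These groups generate $W$, so the system is a model. By Theorem \ref{linear}, $(T,W)$ carries no other root datum.

\step2{The case where $X=\gen x$ is a Sylow $p$-subgroup of $W$.}

Put $G=T\rtimes W$ and $S=T\rtimes X$. The system $\FF_S(G)$ is saturated \cite[Theorem 8.10]{BLO3}. With $j$ given by the type of the root group $R\ge X$, set
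\[
\Gamma=\gen xZ_j,\qquad Q=\Gamma T^X,\qquad A=Q\cap T,\qquad Y=T^X\Gamma'.
\]
Here $\Gamma$ has exponent $p$, and $\Gamma\cap T^X\le\Gamma'$ by (R1) and (R2). Let $\Lambda_Q$ be the group of automorphisms of $Q$ that normalize $\Gamma$, centralize $Y$, and have determinant $1$ on $Q/Y\cong\F_p^2$. It is an extension of $SL_2(p)$ by $\Inn(Q)$. By (R2), the stabilizer of $A$ in $\Lambda_Q$ is induced by $N_G(S)$. The $T$-conjugates $Q'$ of $Q$ partition $S\setminus T$, and $N_G(S)$ permutes the pairs $(Q',\Lambda_{Q'})$.

Let $\FF$ be generated by $\FF_S(G)$ and $\Lambda_Q$. A morphism of $\FF_S(G)$ defined on a subgroup not contained in $T$ is induced by $N_G(S)$. Consider a composite of generators whose intermediate subgroups are not contained in $T$. It can be rewritten as $c_n\lambda$, with $n\in N_G(S)$ and $\lambda$ trivial or in some $\Lambda_{Q'}$. If $\lambda$ sends $P\le A$ into $A$, then either $P\le Y$ or $\lambda$ normalizes $A$. Hence $\FF$ and $\FF_S(G)$ have the same morphisms between subgroups of $T$.

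By \cite[Corollary 1.8]{BLO6}, $\FF$ is saturated if it satisfies the continuity axiom and every subgroup $P$ is conjugate to one that is fully automized and receptive. There are three kinds of subgroups.

(a) $P$ lies neither in $T$ nor in any $Q'$. Then all morphisms defined on $P$, its conjugates or their overgroups lie in $\FF_S(G)$, and there is nothing to prove.

(b) $P$ is toral. We may take $P\le T$ fully normalized in $\FF_S(G)$. It is then fully automized, and receptive for morphisms from subgroups of $T$. If $P'\not\le T$ is a conjugate, then $P'Y/Y$ is a line in some $Q'/Y$, and $N_S(P')\le Q'$. An element of $\Lambda_{Q'}$ sends $P'$ into $T$ and is defined on $N_S(P')$. So $P$ is receptive.

(c) $PY$ is a conjugate of $Q$, say $PY=Q$. Then $P$ is normal in $Q$, and every morphism defined on $P$ extends to $Q$. The group $H=\Aut_\FF(Q)=\Lambda_Q\Aut_G(Q)$ is finite, with Sylow $p$-subgroup $\Aut_S(Q)$. Choose $P$ in its $H$-orbit so that $\Aut_S(Q)$ contains a Sylow $p$-subgroup of its stabilizer. Then $P$ is fully automized. Let $\varphi\in H$ send $P'$ to $P$. If $N_\varphi\le Q$, the required extension is $\varphi$ itself. Otherwise $\varphi$ normalizes the group of transvections of $Q/Y$ with axis $A/Y$. Then $\varphi(A)=A$, so $\varphi\in\Aut_G(Q)$ extends to $S$.

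For continuity, note that the large members of an increasing chain are of the same kind as its union. Kind (a) reduces to $\FF_S(G)$. So does kind (b), after moving source and target into $T$. Kind (c) follows from the finiteness of $H$.

Thus $\FF$ is saturated, all its elements are toral, and $\Aut_\FF(T)=W$. The group $\gen xZ_1$ is toral exactly when $j=2$, so $R_X=R$.
\end{proof}

\section{The proofs of Theorems \ref{thmA}, \ref{thmB} and \ref{thmC}}\label{Proofs}

Let $\FF$ again be arbitrary, with $\DD(\FF)=(T,W_0,\RR)$. Put $N_0=T\gen{N_X\mid X\text{ a root}}$. This is a normal subgroup of $N$, and $[N_0,C]\le T$.

\begin{prop}\label{split}
$N_0\cong T\rtimes W_0$, by an isomorphism that is the identity on $T$ and $W_0$.
\end{prop}

\begin{proof}
Decompose $\DD(\FF)$ as in Section \ref{Models}. Let $N_i$ be generated by the groups $N_X$ with $X\le W_i$. The $N_i$ commute by Lemma \ref{commute}. The kernel $M_i$ of $N_i\to W_i$ lies in $C$, contains $T_i$, and is central modulo $T_i$. It suffices to find a complement $H_i$ to $M_i$ in $N_i$. For then $M_i/T_i$ is a $p$-quotient of $N_i$, and is trivial by \eqref{NX}, so that $H_1\cdots H_k$ is a complement to $T$ in $N_0$.

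If $W_i$ has a Sylow subgroup $X$ of order $p$, then $X$ lifts to $N_X$. Apply Gasch\"utz's theorem, first to $N_i/T_i$ and then to $N_i$.

Suppose that $W_i$ is a Coxeter group from our list. Lift each simple reflection $s$ to an involution $n_s$. If $ss'$ has order $m$, then $z=(n_sn_{s'})^m\in M_i$ is inverted by $n_s$ and $n_{s'}$. So $z\in[T_i,s]\cap[T_i,s']$. If $m=2$, this intersection is trivial, since $s'$ centralizes $[T_i,s]$. If $m>2$, we may assume that a third node $s''$ of the Coxeter graph is joined to $s'$ and not to $s$. Then $s''$ centralizes $[T_i,s]$, while $(s'-1)(s''-1)$ acts on $[T_i,s']$ as multiplication by $1$ or $2$. Again $z=1$. So the $n_s$ generate a complement.

Finally let $W_i=G(m,m,n)$. Lift its diagonal subgroup to a $p'$-subgroup $\Delta\le N_i$. By the Frattini argument $N_i=M_iN_{N_i}(\Delta)$. Since $C_{T_i}(\Delta)=1$, the group $N_{N_i}(\Delta)/\Delta$ is a central extension of $\Sigma_n$ by a $p$-group. It splits, because the elements $z$ above are now both central and inverted.
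\end{proof}

\begin{prop}\label{normal}
Let $\mathcal M$ be a model for $\DD(\FF)$. Then $\FF$ has a normal subsystem of maximal rank that is isomorphic to $\mathcal M$.
\end{prop}

\begin{proof}
Put $S_0=S\cap N_0$. By Proposition \ref{split}, applied to $\FF$ and to $\mathcal M$, we can identify $N_0$ with the group $N$ of $\mathcal M$, and $S_0$ with its Sylow subgroup. By \eqref{NX}, this identifies the groups $N_X$, and hence the cells and the root automorphisms of subgroups of $S_0$. By Theorem \ref{gen}, $\mathcal M$ becomes the subsystem $\EE\subseteq\FF$ generated by $\FF_{S_0}(N_0)$ and these root automorphisms. So $\EE$ is saturated, and every element of $S_0$ is toral. The description also shows that $N_N(S_0)$ normalizes $\EE$.

Let $\varphi$ be one of the generators of $\FF$ in Theorem \ref{gen}, defined on $P$. If $\varphi$ is a root automorphism, it restricts to a root automorphism of $P\cap S_0$. If $\varphi$ lies in $N_\FF(T)$, its restriction to $P\cap S_0$ is conjugation by an element of $N=N_0N_N(S_0)$, by Lemma \ref{toral}(d). Hence $S_0$ is strongly closed. Moreover, every morphism of $\FF$ between subgroups of $S_0$ is a composite of morphisms in $\EE$ and conjugations by $N_N(S_0)$. This gives (N2).

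An element of $\Aut_\EE(S_0)$ is conjugation by some $n\in N_{N_0}(S_0)$. This $n$ normalizes $C_S(S_0)=C_C(S_0)$, and $[n,C_S(S_0)]\le T\cap C_S(S_0)\le Z(S_0)$. This gives (N4).
\end{proof}

\begin{prop}\label{irred}
Every model $\FF$ is irreducible.
\end{prop}

\begin{proof}
Let $\EE$ be normal of maximal rank. Its Sylow subgroup is strongly closed and contains $T$, so it is $S$. By (N2), $\EE$ contains all the maps $\psi^{-1}c_s\psi$ of Theorem \ref{gen}. For a cell $\Gamma$ these induce $SL_2(p)$ on $\Gamma/\Gamma'$, so $\gen x\Gamma'$ is toral in $\EE$. Hence every root $X\le\Aut_S(T)$ of $\FF$ is a root of $\EE$, of the same type, and $R_X\le\Aut_\EE(T)$. As $\Aut_\EE(T)$ is normal in $W$, it equals $W$.

Let $Q\ge T$ be fully normalized and $\alpha\in\Aut_\FF(Q)$. By the extension axiom in $\EE$, some $\beta\in\Aut_\EE(Q)$ agrees with $\alpha$ on $T$. Since $C_S(T)=T$, the map $\beta^{-1}\alpha$ stabilizes $1\le T\le Q$, and so lies in $\Aut_S(Q)$. By Alperin's theorem, $N_\FF(T)\subseteq\EE$. Now $\EE=\FF$ by Theorem \ref{gen}.
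\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
By Proposition \ref{normal}, an irreducible system $\FF$ is isomorphic to any model for $\DD(\FF)$. By Propositions \ref{exist} and \ref{irred}, every root datum has a model, and that model is irreducible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
The irreducible systems are exactly the models. So the equivalence follows from the decomposition in Section \ref{Models}, Lemma \ref{quot} and Proposition \ref{exist}.

Let $\FF$ be as in (iii). Its center $Z=C_T(W)$ is finite. Since $W$ is generated by $p'$-elements, $C_{T/Z}(W)=1$. By Lemma \ref{quot} we may assume that $Z=1$, and we must show that $\FF$ is simple.

Let $\EE$ be normal over $S_1$. If $S_1\not\le T$, then $S_1\cap T\ge[T,S_1]$ is infinite and $W$-invariant. So $T\le S_1$ and $\EE=\FF$. Suppose that $S_1\le T$, and let $\Gamma$ be a cell with root $X$. Then $S_1\cap\Gamma$ is invariant under the root automorphisms of $\Gamma$, so it lies in $\Gamma'$. Hence $[S_1,N_X]\le S_1\cap T_X\le\Gamma'$. By coprime action $N_X$ centralizes $S_1$. Thus $S_1\le C_T(W)=1$.
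\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Part (i) holds in every model. For (ii), a finite subgroup of $GL_r(\Z_p)$ embeds in $GL_r(\F_p)$, and a finite group has finitely many $\Z_p$-lattices of rank $r$ up to isomorphism. So there are finitely many root data of rank $r$. In (iii), $\FF$ is irreducible with trivial center. So it is a direct product of systems listed in Theorem \ref{thmA}(i)--(iii), and there is only one factor because direct factors are normal.
\end{proof}

\begin{expl}
In rank less than $p-1$ there are no $p$-cycles, so the torus is the only irreducible system. This includes \cite[Theorem 1(i)]{G}.

For $p=3$ and rank $2$, a nontrivial $W$ is a reflection group, isomorphic to $\Sigma_3$, $D_{12}$ or $GL_2(3)$. The group $D_{12}$ is excluded by (R3). The group $\Sigma_3$ has two lattices, which give $SU(3)$ and $PU(3)$. The group $GL_2(3)$ has one lattice, and it carries one root datum of each type. So, counting the torus, there are exactly five irreducible $3$-local compact groups of rank $2$. The example in \cite[\S5]{G} is the one with $W=GL_2(3)$ and roots of type $PU$.
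\end{expl}

\appendix

\section{Linear groups generated by root groups}

The \emph{support} of a group or element $H$ acting on $V$ is $[V,H]$. We write $U_X=[V,X]$, and call $X=O_p(R)$ a root when $R\in\RR$. A root group is generated by the conjugates of an element $\sigma$ of order $p-1$. The support of $\sigma$ has dimension $p-2$, and $\det\sigma=-1$. The involution in $\gen\sigma$ has support of dimension $(p-1)/2$.

We quote two results. Call a finite irreducible subgroup of $GL_n(\mathbb C)$ \emph{strongly primitive} if it is primitive and preserves no tensor decomposition, even up to a permutation of the factors. Modulo scalars, such a group normalizes either an irreducible quasisimple group, or an irreducible extraspecial $\ell$-group with $n$ a power of $\ell$ \cite[Proposition 2.8]{GT}.
\begin{itemize}
\item[(GS)] Let $n>10$. A strongly primitive group containing a nontrivial element with support of dimension at most $2$ is, modulo scalars, $A_{n+1}$ or $\Sigma_{n+1}$ on the deleted permutation module. This is the characteristic zero case of \cite[Theorem 7.1]{GS}, and goes back to Huffman and Wales.
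\item[(HM)] Let $H$ be a quasisimple irreducible subgroup of $GL_n(\mathbb C)$, with $8\le n\le10$. If $25$ divides $|\Aut(H)|$, then $H$ is the derived group of the reflection group $\Sigma_{10}$, $\Sigma_{11}$ or $W(E_8)$. This is read from the tables in \cite{HM}.
\end{itemize}

\begin{thm}\label{linear}
Let $(T,W,\RR)$ be a root datum such that $W$ acts irreducibly on $V$ and $p^2$ divides $|W|$. Then $W$ is one of the reflection groups in Theorem \ref{thmA}(i) and (ii), and $\RR$ is determined by $W$.
\end{thm}

\begin{proof}
It suffices to show that $W$ is generated by reflections. Indeed, by the list in \cite{CE}, $W$ is then a group from Theorem \ref{thmA}(i) or (ii), or $G(m,k,n)$ with $m\mid p-1$ and $n\ge2p$. In each of these groups, the pointwise stabilizer of the fixed space of a $p$-cycle $X$ is a reflection subgroup $\Sigma_p$. So a root group must be $N_{\Sigma_p}(X)$. In $G(m,k,n)$ these groups generate only $G(m,m,n)$. The $p$-cycles form one conjugacy class, except in $W(F_4)$. There they form two, and both are needed to generate.

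If $p=3$, each $\sigma$ is a reflection. So let $p\ge5$. Put $n=\dim V$, and note that $n\ge2p-2$.

\step1{The normal closure $K$ of any root $X$ is absolutely irreducible.}

Under $K$, the space $V$ is a sum of pairwise non-isomorphic irreducible summands, each containing a conjugate of $U_X$. They are permuted by $W$. No $\sigma$ can move one, since its support is too small. So $K$ is irreducible over $\Q_p$. Its commutant embeds in $\operatorname{End}_X(U_X)=\Q_p(\zeta)$, on which the element $\sigma$ of the root group of $X$ generates the Galois group. If the commutant contained an element $a\notin\Q_p$, then $C_V(\sigma)\cap aC_V(\sigma)=0$. This is impossible, since $\dim C_V(\sigma)=n-p+2>n/2$.

\step2{The case where $W$ is imprimitive over $\mathbb C$.}

By Step 1, each root moves some block. By the size of its support, the blocks are lines, and the root permutes $p$ of them and centralizes the others. Its root group then permutes a basis of these $p$ lines as $AGL_1(p)$, and centralizes the others. In particular, the product of the nonzero entries of each element of $W$ is $1$. The image of $K$ in $\Sigma_n$ is transitive and generated by $p$-cycles, so it is primitive. As $n\ge p+3$, Jordan's theorem \cite[Theorem 13.9]{Wi} shows that it contains $A_n$. So $W$ maps onto $\Sigma_n$.

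Fix a root group $R$, its set $I$ of $p$ lines, and a basis of them permuted by $R$. Let $W_I$ centralize all the other lines. Its image in $\Sigma_I$ is normal and contains $AGL_1(p)$, so it is $\Sigma_I$. Let $\mu_m$ be the group generated by the ratios of the entries, within $I$, of the diagonal elements of $W_I$. Taking commutators with lifts of transpositions shows that $W_I$ contains the diagonal subgroup $\Delta$ of $G(m,m,p)$.

Characteristic polynomials are defined over $\Q_p$, so $W_I$ contains neither $\operatorname{diag}(\zeta,\zeta^{-1},1,\dots,1)$ nor the scalar $\zeta$ on $I$. Hence $p\nmid m$, and $\Delta$ is the full diagonal subgroup of $W_I$. The stabilizer in $W_I$ of a line in $I$ acts on it by a character $\chi$. Then $\chi^m$ factors through $\Sigma_{p-1}$ and is trivial on the odd permutation $\sigma$, so $\chi^m=1$. Thus $W_I=G(m,m,p)$. Every root group therefore lies in a reflection subgroup, as required.

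\step3{$W$ contains a nontrivial element with support of dimension at most $2$.}

For $p=5$, take $\sigma^2$. Let $p\ge7$, and suppose that there is no such element. Extend scalars to an unramified extension of $\Q_p$ that splits all $p'$-subgroups of $W$. For a subspace $F$, let $W_F$ be generated by the root groups with support in $F$. Call $F$ a \emph{flat} if $W_F\ne1$ acts irreducibly on it. The sum of two flats with nonzero intersection is a flat. If $\dim F<2p-2$, then $W_F$ has Sylow subgroups of order $p$, so its roots are conjugate.

Let $F$ be a flat of dimension $p+d$, with $1\le d<p-2$, and let $X\le W_F$ be a root. Its normalizer in $W_F$ is $(X\times C_F)\gen\sigma$, with $C_F$ a $p'$-group. By the Green correspondence, a lattice in $F$ restricts to this normalizer as the sum of a projective lattice and a nontrivial indecomposable one \cite[\S20]{CR}. On $X$ the latter is a multiple of one indecomposable lattice, which is trivial, cyclotomic or free \cite[\S34B]{CR}. As $F$ contains the cyclotomic representation once and $\dim F>p$, the projective part has rank $p$ and $X$ centralizes the other part. Since $\sigma$ centralizes $C_V(X)$, we obtain
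\[
F=\Pi\oplus\Theta,\qquad\Pi=U_X\oplus\ell,
\]
where $\ell$ is a line centralized by $X$, the group $C_F$ acts on $\Pi$ by scalars, and $\Theta$ is a nontrivial absolutely irreducible $C_F$-module of dimension $d$.

Take a flat $F_1$ that is maximal subject to having dimension at most $p+1$. By Step 1, some involution $\tau$ in a root group does not normalize it. Then $F_1+\tau F_1$ is a flat of dimension between $p+2$ and $(3p+1)/2<2p-2$. So we may fix $F$ as above with $d\ge2$ minimal. The group $D=[C_F,C_F]$ is nontrivial, with support $\Theta$. Hence $d\ge3$.

We claim that every flat $F'$ with $U_X\le F'<F$ lies in $\Pi$. By minimality, $\dim F'\le p+1$. Suppose that $\dim F'=p+1$, and take $h\in C_{F'}$ acting nontrivially on the line $\Theta$ belonging to $F'$. Since $h$ is not a reflection, it acts on $U_X$ by a scalar $\lambda\ne1$. As $h\in C_F$, it acts on $\ell$ by $\lambda$ too, so $\Pi\le F'$. Thus in every case, adding the $C_F$-conjugates of $F'$ one at a time raises the dimension by at most one at each stage. If $F'\not\le\Pi$, their sum contains $U_X\oplus\Theta$, and we meet a flat of dimension $p+2$. This contradicts the minimality of $d$, and proves the claim.

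For a root $Y\le W_F$, define $\Pi_Y$ and $\Theta_Y$ by conjugation. If $U_Y\le\Pi$, then $Y$ is conjugate to $X$ in $W_{U_X+U_Y}$, so $\Pi_Y=\Pi$. Suppose that $\Pi_Y\ne\Pi$. Then $U_X+U_Y=F$ by the claim, so $U_Y$ projects onto $\Theta$. The $D$-conjugates of $U_Y$ meet one another, because $d<p-1$. Their sum $U_Y+\Theta$ is therefore a flat, of dimension less than $p+d$. By the claim for $Y$, we get $\Theta\le\Pi_Y$.

Choose one root $Y$ for each of the distinct spaces $\Pi_Y$. The corresponding $\Theta_Y$ are independent, since each meets $\Pi_Y$ trivially while all the others lie in $\Pi_Y$. There are at least $p+1$ of them. Indeed, there is more than one, and a space $\Pi_Y$ normalized by $X$ contains $U_X$ and so equals $\Pi$. Hence $(p+1)d\le p+d$, which is absurd.

\step4{The case where $W$ is primitive over $\mathbb C$.}

Let $x$ generate a root. Its only repeated eigenvalue is $1$, of multiplicity $n-p+1\ge n/2$. If $x=a\otimes b$ with both factors of degree at least $2$, then neither factor has a repeated eigenvalue, and that multiplicity is at most $\sqrt n$. If $x$ permuted tensor factors nontrivially, its trace $n-p$ would be at most $n/2^{p-1}$. Both are impossible, so $W$ is strongly primitive.

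If $n>10$, apply Step 3 and (GS). Otherwise $p=5$ and $8\le n\le10$. The scalars in $W$ have order dividing $4$, and $25$ divides neither $|Sp_6(2)|$ nor $|Sp_4(3)|$. So the extraspecial case does not occur, and (HM) applies. In all cases
\[
[W^*,W^*]\le W\le\mathbb C^\times W^*,\qquad\text{where }W^*=\Sigma_{n+1}\text{ or }W(E_8).
\]
Write $\sigma=\lambda w$ with $w\in W^*$. Then $\lambda^{-1}$ is an eigenvalue of the real matrix $w$, of multiplicity $n-p+2\ge n/2+1$. So $\lambda=\pm1$. In $\Sigma_{n+1}$ the eigenvalue $-1$ has multiplicity at most $(n+1)/2$, and $W(E_8)$ contains $-1$. Hence every $\sigma$ lies in $W^*$. Since $\det\sigma=-1$, we conclude that $W=W^*$.
\end{proof}

\end{document}
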